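\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\bh}{\mathbf h}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}

\begin{document}
\title[Dynamic scaling for the critical Ising model]{Dynamic scaling for the critical Ising model\\ on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

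\begin{abstract}
The dynamic scaling hypothesis predicts that near a critical point all forms of relaxation are governed by one relation between time and length. For Glauber dynamics of the critical planar Ising model, the inverse gap $\tau(n)$ on the $n\times n$ torus is known to lie between two powers of $n$, but the exponents are far apart.

We prove scaling relations at the critical temperature without determining $\tau$. If $L$ is the inverse function of $\tau$, then on $\Z^2$ the magnetization started from all-plus and the equilibrium autocorrelation have orders $L(t)^{-1/8}$ and $L(t)^{-1/4}$, up to constants. In a small field $h$ the infinite-volume inverse gap is $\tau(h^{-8/15})^{1+o(1)}$. On the torus, the total-variation distance from equilibrium of the chain started from all-plus has order $e^{-t/\tau(n)}$, uniformly in $n$ and $t$. Hence this chain has no cutoff, in contrast with every higher temperature.

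The main step shows that the slowest mode of the torus can be replaced by an observable that is supported on a small box, is equally slow, and responds to distant boundary conditions.
\end{abstract}

\maketitle

\section{Introduction}

As a spin system approaches its critical point, its dynamics slows down. The \emph{dynamic scaling hypothesis} (see Hohenberg and Halperin~\cite{HH}) asserts that a single exponent $z$ describes this: fluctuations of linear size $\ell$ relax in time $\ell^z$, whether $\ell$ is the side of a finite system, a correlation length, or the scale reached by a system evolving from an ordered state. The hypothesis is used routinely in numerical work, where $z\approx2.17$ is measured for the planar Ising model either from finite-size gaps~\cite{NB} or from the predicted decay $t^{-1/(8z)}$ of the magnetization~\cite{Suzuki,Ito}. These two quantities are of quite different kinds. The first concerns small fluctuations on a finite torus, and the second concerns an infinite system far from equilibrium.

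A related question is the shape of the convergence. Lubetzky and Sly~\cite{LS13} proved that on the torus $\T_n=(\Z/n\Z)^2$, for every $\beta<\beta_c$ and also in every nonzero field, the dynamics has \emph{cutoff}: its distance from equilibrium falls abruptly at time $\lambda_\infty^{-1}\log n$, where $\lambda_\infty$ is the infinite-volume gap. Their result leaves open how $\lambda_\infty$ vanishes at the critical point, and what replaces cutoff there.

We study these questions for the continuous-time heat-bath dynamics at $\beta_c=\frac12\log(1+\sqrt2)$. Let $\tau(n)$ be its inverse spectral gap on $\T_n$ with no field, and put
\[ L(t)=\min\{n\geq3:\tau(n)\geq t\}\,,\qquad \ell_h=\lceil h^{-8/15}\rceil\quad(h>0)\,.\]
The length $\ell_h$ is the order of the static correlation length in a field $h$~\cite{CJN}. We write $a\asymp b$ when $a/b$ lies between two positive absolute constants.

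\begin{maintheorem}\label{thm-scaling}
Let $(X_t)$ be the Glauber dynamics for the critical Ising model on $\Z^2$, and let $\E_+$ and $\E_{\rm eq}$ refer to the all-plus and the stationary start. For all $t\geq1$,
\begin{equation}\label{eq-main}
\E_+X_t(0)\asymp L(t)^{-1/8}\,,\qquad \E_{\rm eq}\big[X_0(0)X_t(0)\big]\asymp L(t)^{-1/4}\,.
\end{equation}
Let $\lambda_\infty(h)$ be the spectral gap on $\Z^2$ at $\beta_c$ in a field $h$. There is $c>0$ such that for every $\eta>0$ and all sufficiently small $h>0$,
\begin{equation}\label{eq-main-field}
c\,\tau(\ell_h)\leq\lambda_\infty(h)^{-1}\leq\ell_h^{\,\eta}\,\tau(\ell_h)\,.
\end{equation}
\end{maintheorem}

Since $\tau$ grows regularly (Theorem~\ref{thm-growth} below), the following four statements are therefore equivalent for any $z$:
\begin{gather*}
\tau(n)=n^{z+o(1)}\,,\qquad \lambda_\infty(h)=h^{8z/15+o(1)}\,,\\
\E_+X_t(0)=t^{-1/(8z)+o(1)}\,,\qquad \E_{\rm eq}[X_0(0)X_t(0)]=t^{-1/(4z)+o(1)}\,.
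\end{gather*}

Our second result describes the convergence on the torus. Let $\mu_n$ be the critical Gibbs measure on $\T_n$, and let $d_n^+(t)=\|\P_+(X_t\in\cdot)-\mu_n\|_{\rm TV}$.

\begin{maintheorem}\label{thm-nocutoff}
There is an absolute constant $C$ such that for all $n\geq3$ and $t\geq0$,
\[ \tfrac12\,e^{-t/\tau(n)}\leq d_n^+(t)\leq C\,e^{-t/\tau(n)}\,.\]
Moreover, $\limsup_n d_n^+(s\tau(n))<1$ for every $s>0$. In particular, the critical dynamics started from all-plus has mixing time of order $\tau(n)$ and has no cutoff. For every initial state $\sigma$ and every increasing event $E$ one also has $|\P_\sigma(X_t\in E)-\mu_n(E)|\leq Ce^{-t/\tau(n)}$.
\end{maintheorem}

\subsection{Background and previous work}
The Ising model on a finite graph with vertex set $V$, in a field $\bh:V\to\mathbb R$, is the measure on $\{\pm1\}^V$ given by
\[ \mu_\bh(\sigma)\propto\exp\Big(\beta\sum_{x\sim y}\sigma_x\sigma_y+\sum_x\bh_x\sigma_x\Big)\,.\]
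Throughout, $\beta=\beta_c$. In the Glauber dynamics each spin is resampled at rate one from its conditional law given the others.

The classical lower bound $\tau(n)\geq cn^{7/4}$ uses the magnetization as a test function; see Halperin~\cite{Halperin} and~\cite{LS12}. Masaoka, Soejima and Watanabe~\cite{MSW} raised the exponent to $2$, up to logarithms. The polynomial upper bound is due to Lubetzky and Sly~\cite{LS12}, who combined block dynamics with the crossing estimates of Duminil-Copin, Hongler and Nolin~\cite{DHN}. Bauerschmidt and Dagallier~\cite{BD} proved polynomial bounds in dimensions $d\geq5$, and Hu~\cite{Hu} studied polynomial relaxation in infinite volume. For the Ising model on the complete graph, the critical mixing time and the absence of cutoff were established in~\cite{LLP,DLP}, by reduction to a one-dimensional chain.

The known planar bounds lose a power of the length scale, so they do not give relations between exponents. The standard comparison of mixing and relaxation times for monotone chains loses a factor $\log n$, which is exactly the factor that separates cutoff from its absence. Like Kesten's static scaling relations for percolation~\cite{Kesten}, our results compare unknown quantities directly.

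\subsection{Comparing scales, fields and boundary conditions}
Both theorems rest on the following one.

\begin{maintheorem}\label{thm-growth}
There are absolute constants $c,C>0$ such that for all $3\leq m\leq n$,
\[ c\,(n/m)^{7/4}\leq\tau(n)/\tau(m)\leq C\,(n/m)^{C}\,.\]
In any constant field, the inverse gap on $\T_n$ is at most $C\tau(n)$. With no field and any fixed boundary condition, the inverse gap on $\{-n,\dots,n\}^2$ is at least $c\,\tau(n)$.
\end{maintheorem}

We do not address the existence or the value of $z$, nor the approach to criticality through $\beta\uparrow\beta_c$. The total-variation estimate in Theorem~\ref{thm-nocutoff} is for the ordered start. For an arbitrary start it controls monotone events, and for the worst-case mixing time it gives only the usual bound $O(\tau(n)\log n)$.

\subsection{Main techniques}
The proof is an induction on the side length with three components.

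First, we dominate the dynamics by one in a slowly decreasing field. While the correlation length is $n/K$, the field can be halved in $O(K)$ steps, each taking roughly the relaxation time of a torus of side $n/K$. Since $7/4>1$, the induction hypothesis makes the total time a small fraction of $\tau(n)$. This is a form of simulated annealing; see~\cite{HMRW} for a general treatment.

Second, we localize the slowest mode. Resolvents of the dynamics in a box with plus boundary are local and slow. Suppose that all slow local observables were nearly constant. Crossing estimates would then yield a Harnack inequality for slow observables on the whole torus, and would force these to be constant too.

Third, we show that a slow local observable can be chosen to correlate with distant spins as strongly as a block spin does. The sum of its translates is then a test function on a larger torus. This is the argument of~\cite{Halperin} with spins replaced by blocks, and it closes the induction. The correlation bound uses Eldan's stochastic localization~\cite{Eldan} together with the inequality of Ding, Song and Sun~\cite{DSS}, two tools whose close relatives are combined in~\cite{BD} for a different purpose.

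\section{Preliminaries}
Unless a dependence is indicated, $c$ and $C$ are positive absolute constants that may change from line to line. Let $\Lambda_r=\{-r,\dots,r\}^2$, $\Lambda_r(x)=x+\Lambda_r$ and $M_B=\sum_{x\in B}\sigma_x$. On a torus, $M$ is the total magnetization. Distances are in the sup norm. We write $\mu_{n,\bh}$ for the Gibbs measure on $\T_n$, $\mu^\xi_{B,\bh}$ for the one on a box $B$ with boundary condition $\xi$, and $\mu_{\infty,h}$ for the one on $\Z^2$. A zero field is omitted from the notation.

\subsection{Glauber dynamics and monotonicity}
Let $\cI(B)$ be the set of increasing functions of $\sigma_B$ with values in $[0,1]$, and let $\cI=\cI(V)$. The semigroup in the field $\bh$ is $P_t^\bh$, and the one in $B$ with boundary condition $\xi$ is $P_t^{B,\xi,\bh}$. The two constant configurations are denoted by $\pm$.

By the monotone coupling, these semigroups preserve $\cI$, and on $\cI$ they increase with the field. If $g\in\cI(B)$ and $\bh\leq\bh'$ on $B$, then
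\begin{equation}\label{eq-mono}
P_t^\bh g\leq P_t^{B,+,\bh'}g\,,\qquad\mu_\bh(g)\leq\mu^+_{B,\bh'}(g)\,.
\end{equation}
We use these facts and their spin-flipped versions freely. Ising measures and their marginals satisfy the FKG lattice condition. Raising the field, or imposing a plus boundary, multiplies each marginal by an increasing function.

For $g\in\cI$ the function $t\mapsto P_tg(+)$ is nonincreasing. By reversibility, the density of $P_t(+,\cdot)$ is $\sigma\mapsto P_t(\sigma,+)/\mu(+)$, which is increasing. The spectral gap has an increasing eigenfunction~\cite{Nacu}.

Fix $h_0\geq2$ so large that, whenever $\bh\geq h_0/2$, the coupled chains started from $\pm$ disagree at a given site at time $t$ with probability at most $e^{-t/2}$. Such an $h_0$ exists by path coupling. For these fields the inverse gap is at most $2$.

\subsection{Dirichlet forms and resolvents}
For a positive measure $\pi$ on $\{\pm1\}^V$, define
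\begin{gather*}
\cL_\pi f=\sum_x\big(\pi(f\mid\sigma_{V\setminus x})-f\big)\,,\qquad\cE_\pi(f)=-\pi(f\cL_\pi f)\,,\\
R^\pi_\lambda=\int_0^\infty\lambda e^{-\lambda t}e^{t\cL_\pi}dt\,.
\end{gather*}
The spectral theorem gives
\begin{equation}\label{eq-spectral}
\|f-e^{t\cL_\pi}f\|^2_{L^2(\pi)}\leq t\,\cE_\pi(f)\,,\qquad\|f-R^\pi_\lambda f\|^2_{L^2(\pi)}\leq\cE_\pi(f)/\lambda\,.
\end{equation}
Suppose that $\pi$ is one of our Ising measures with $|\bh|\leq2h_0$, that $\pi_B$ is its marginal on $B$, and that $f$ depends only on $\sigma_B$. Since conditional spin probabilities are bounded below,
\begin{equation}\label{eq-marginal}
\cE_\pi(f)\leq\cE_{\pi_B}(f)\leq C\,\cE_\pi(f)\,.
\end{equation}
The next lemma moves a bound on the Dirichlet form from one measure to another, with no bound on their relative density.

\begin{lemma}\label{lem-resolvent}
Suppose that $\pi'/\pi$ is increasing or decreasing. If $G\in\cI$ and $|\cL_\pi G|\leq\lambda$, then $\cE_{\pi'}(G)\leq\lambda$. This applies to $G=R_\lambda^\pi g$ whenever $g\in\cI$ and $\pi$ satisfies the FKG lattice condition.
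\end{lemma}
\begin{proof}
If $\pi'/\pi$ is increasing, each update is more likely to give a plus under $\pi'$ than under $\pi$. Thus $\cL_{\pi'}G\geq\cL_\pi G\geq-\lambda$, and $\cE_{\pi'}(G)=-\pi'(G\cL_{\pi'}G)\leq\lambda$. If $\pi'/\pi$ is decreasing, then $\cL_{\pi'}G\leq\lambda$, and $\cE_{\pi'}(G)=\pi'((1-G)\cL_{\pi'}G)\leq\lambda$. Finally, $G=R_\lambda^\pi g$ lies in $\cI$ and satisfies $\cL_\pi G=\lambda(G-g)$.
\end{proof}

\subsection{Critical correlations and spatial mixing}
We use three published static results. See~\cite{Grimmett} for the FK representation and the Edwards--Sokal coupling.

\begin{enumerate}[(S1)]
\item \emph{Crossing and arm estimates}~\cite{DHN}. Consider the critical FK-Ising model with arbitrary boundary conditions. An annulus of fixed aspect ratio contains an open circuit around its hole with probability at least $c$, and the same holds for dual circuits. The probability that $0$ is connected to the boundary of $\Lambda_r$ is of order $r^{-1/8}$.

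The following are standard consequences. We have $\mu^+_{\Lambda_r}(\sigma_0)\leq Cr^{-1/8}$. On $\Z^2$ and on tori, $\mu(\sigma_x\sigma_y)\asymp(1+|x-y|)^{-1/4}$. Under $\mu^-_{\Lambda_{2r}}$, a circuit of plus spins in $\Lambda_{2r}\setminus\Lambda_r$ surrounds $\Lambda_r$ with probability at least $c$.

\item \emph{The Ding--Song--Sun inequality}~\cite{DSS}. For a ferromagnetic Ising model on a finite graph and any field $\bh$, of any signs,
\[0\leq\cov_{\mu_\bh}(\sigma_x,\sigma_y)\leq\mu_0(\sigma_x\sigma_y)\,.\]

\item \emph{Necklaces}~\cite[Section~3]{CJN}. There is an integer $\kappa\geq2$ with the following property. For every $\epsilon>0$ there is $H\geq1$ such that, for $s\geq H$ and $h\geq Hs^{-15/8}$, the FK model on $\Lambda_{\kappa s}$ with free boundary and field $h$ has, with probability at least $1-\epsilon$, a lattice circuit around $\Lambda_s$ all of whose sites are connected to the ghost vertex.

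This event is increasing. Hence, under $\mu_\infty$ tilted by $\exp(hM_{\Lambda_{\kappa s}})$, a plus circuit in $\Lambda_{\kappa s}$ surrounds $\Lambda_s$ with probability at least $1-\epsilon$.
\end{enumerate}

Let $W=\sum_xw_x\sigma_x$ be supported on a set of diameter at most $r$, where $r\geq1$. By (S1) and (S2), for every field and boundary condition,
\begin{equation}\label{eq-var}
\var W\leq v:=C\|w\|_\infty^2r^{15/4}\,,\qquad\E\, e^{s(W-\E W)}\leq e^{s^2v/2}\,.
\end{equation}
The second bound follows by integrating the first twice along the tilts by $e^{sW}$.

\begin{lemma}\label{lem-mixing}
Let $r\geq1$.
\begin{enumerate}[(a)]
\item If $\bh\geq0$ and $g\in\cI(\Lambda_r)$, then $\mu^-_{\Lambda_{2r},\bh}(g)\geq c\,\mu^+_{\Lambda_{2r},\bh}(g)$.
\item The marginals on $\Lambda_r$ of the zero-field measures $\mu^\xi_{\Lambda_{2r}}$ are within a factor $C$ of one another.
\item If $0<h\leq h_0$ and $\bh\geq h$, then the marginals on $\Lambda_r$ of the measures $\mu^\xi_{\Lambda_{2r},\bh}$ are within total-variation distance $Ce^{-cr/\ell_h}$ of one another.
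\end{enumerate}
\end{lemma}
\begin{proof}
Write $\mu^\xi=\mu^\xi_{\Lambda_{2r},\bh}$, and let $p$ be the $\mu^-$-probability that a plus circuit in $\Lambda_{2r}\setminus\Lambda_r$ surrounds $\Lambda_r$. Conditioning on the outermost such circuit gives
\begin{equation}\label{eq-circuit}
\mu^-(g)\geq p\,\mu^+(g)\qquad\text{for }g\in\cI(\Lambda_r)\,.
\end{equation}
If $\bh\geq0$ then $p\geq c$ by (S1), which proves (a).

The ratio of the marginals of $\mu^\xi$ and $\mu^-$ is increasing, so its extreme values occur at the two constant configurations. At zero field these values lie in $[c,1/c]$, by (a) and its spin-flipped version. This proves (b).

For the same reason, the total-variation distance between these marginals is attained on an increasing event. By \eqref{eq-circuit} it is at most $1-p$. Fix a small $\epsilon$ and let $s=\lceil H\rceil\ell_h$, with $H$ from (S3). Call $x\in s\Z^2$ bad if no plus circuit in $\Lambda_{\kappa s}(x)$ surrounds $\Lambda_s(x)$.

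By (b), the marginals of $\mu^-_{\Lambda_{2\kappa s}}$ and $\mu_\infty$ on $\Lambda_{\kappa s}$ are within a factor $C$. After both are tilted by $\exp(hM_{\Lambda_{\kappa s}})$, they are within a factor $C^2$. By (S3) and monotonicity, $x$ is therefore bad with probability at most $C^2\epsilon$, conditionally on any configuration outside $\Lambda_{2\kappa s}(x)$.

We may assume that $r/s$ is large. If there is no plus circuit around $\Lambda_r$, a $*$-path of minus spins crosses the annulus. Its middle part yields a $*$-path of at least $cr/s$ bad points. For $\epsilon$ small enough, a Peierls count over well-separated points of such paths gives $1-p\leq Ce^{-cr/s}$.
\end{proof}

Call two families of measures \emph{comparable} if, for every $p<\infty$, the density of each with respect to the other is uniformly bounded in $L^p$. This relation is transitive and passes to marginals. By \eqref{eq-var}, adding a field of size $O(n^{-15/8})$ on a set of diameter $O(n)$ gives comparable measures.

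The last lemma of this section uses duplicated variables, as in~\cite{Lebowitz}.

\begin{lemma}\label{lem-tilt}
Let $\pi$ be a ferromagnetic Ising measure in any field. Let $W=\sum_xw_x\sigma_x$ with $w\geq0$, and let $\pi_s\propto e^{sW}\pi$. If $\var_{\pi_s}W\leq v$ for $|s|\leq2$, then for $F\in\cI$,
\[\pi_1(F)-\pi_{-1}(F)\leq2e^{2v}v^{1/4}\cov_\pi(F,W)^{1/2}\,.\]
\end{lemma}
\begin{proof}
Center $W$ under $\pi$ and put $Z_s=\pi(e^{sW})$, so that $1\leq Z_s\leq e^{s^2v/2}$ for $|s|\leq2$. Let $\sigma,\sigma'$ be independent samples from $\pi$, and set $S=W(\sigma)+W(\sigma')$ and
\[Y=\tfrac12\E\big[(F(\sigma)-F(\sigma'))(W(\sigma)-W(\sigma'))\mid\sigma+\sigma'\big]\,.\]
Given $\sigma+\sigma'$, the restriction of $\sigma$ to $\{\sigma\neq\sigma'\}$ is a zero-field ferromagnet. Both factors are odd increasing functions of it, so $Y\geq0$ by FKG. Also $Z_s^2\cov_{\pi_s}(F,W)=\E[Ye^{sS}]$. For $|s|\leq1$, Cauchy--Schwarz gives
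\[\cov_{\pi_s}(F,W)\leq(\E Y)^{1/2}\big(\E[Ye^{2sS}]\big)^{1/2}\leq\cov_\pi(F,W)^{1/2}Z_{2s}\,v^{1/4}\,.\]
Integrating over $s\in[-1,1]$ completes the proof.
\end{proof}

\section{Reducing relaxation in a field to smaller tori}
This section shows that control of smaller tori lets the dynamics quickly follow a field down to size of order $n^{-15/8}$.

\begin{definition}
A field is \emph{flat} if all its values lie between $h$ and $2h$ for some $h\in\mathbb R$. Let $\tau^*(n)$ be the supremum of the inverse gap on $\T_n$ over flat fields. A pair $(n,\Theta)$ is \emph{admissible} if
\[\tau^*(m)\leq\Theta\,(m/n)^{7/4}\qquad\text{for all }3\leq m\leq n\,.\]
\end{definition}
Note that $1\leq\tau(n)\leq\tau^*(n)<\infty$. In particular, admissibility implies $\Theta\geq(n/3)^{7/4}$.

\begin{theorem}\label{thm-anneal}
There are absolute constants $K_0,C_0\geq4$ with the following property. Let $(n,\Theta)$ be admissible, let $K_0\leq K\leq n$, and put
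\[h_K=(K/n)^{15/8}\,,\qquad t_K=C_0\Theta K^{-1/2}\,,\qquad\epsilon_K=C_0/K\,.\]
Then the following hold for all $t\geq t_K$.
\begin{enumerate}[1.]
\item On $\T_n$, for every flat $\bh$ with values in $[h_K,h_0]$ and every $g\in\cI$,
\[P_t^\bh g(+)\leq\mu_{n,\bh}(g)+\epsilon_K\,,\qquad\mu_{n,h_K}(P_t^\bh g)\geq\mu_{n,\bh}(g)-\epsilon_K\,.\]
\item Let $n\leq m\leq4n$ and $g\in\cI(\Lambda_m)$. If $a\leq b$ both lie in $[h_K,h_0]$, or both lie in $[-h_0,-h_K]$, then
\[\mu^+_{\Lambda_{2m},b}\big(P_t^{\Lambda_{2m},+,a}g\big)\leq\mu^+_{\Lambda_m,a}(g)+\epsilon_K\,.\]
When $a>0$, the same bound holds for $P_t^{\Lambda_{2m},+,a}g(+)$.
\end{enumerate}
\end{theorem}

By Part~1 and monotonicity, the zero-field dynamics on $\T_n$ satisfies
\begin{equation}\label{eq-sandwich}
\mu_{n,-h_K}(g)-\epsilon_K\leq P_tg\leq\mu_{n,h_K}(g)+\epsilon_K\qquad(g\in\cI,\ t\geq t_K)\,.
\end{equation}

\subsection{Changing the field by a factor of two}

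\begin{lemma}\label{lem-stage}
There is an absolute constant $C_1$ with the following property. Let $0<h\leq h_0$ and $\ell=\ell_h$, let $k\geq4$ be an integer, and let $\rho=\lceil C_1\ell\log k\rceil$. Let $D$ be a torus of side at least $10\rho$, or a box with a fixed boundary condition. Let $U\subset D$ have diameter at most $k\ell$, with $\Lambda_{4\rho}(x)\subset D$ for all $x\in U$. Let $\ba\leq\bb$ be fields on $D$ that agree off $U$ and take all their values in $[h,2h]$, or all in $[-2h,-h]$. Then for $g\in\cI(D)$ and $t\geq C_1k\log k\cdot\tau^*(10\rho)$,
\[\mu_\bb(P_t^\ba g)\leq\mu_\ba(g)+1/k\,,\qquad\mu_\ba(P_t^\bb g)\geq\mu_\bb(g)-1/k\,.\]
\end{lemma}
\begin{proof}
By symmetry we may take the fields positive. Put $s=t/k$ and $\zeta=k^{-p}$, where $p$ is a large absolute constant and $C_1$ is large in terms of $p$. Fix a field $\bc$ with $\ba\leq\bc\leq\bb$.

We first claim that for $x\in U$ and $u\in\cI(\Lambda_\rho(x))$,
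\begin{equation}\label{eq-localL1}
\|P_s^\bc u-\mu_\bc(u)\|_{L^1(\mu_\bc)}\leq C\zeta\,.
\end{equation}
Copy $\Lambda_{4\rho}(x)$ with its field into $\T_{10\rho}$, and put the field $h$ on the remaining sites. Let $\tilde\mu$ and $\tilde P$ be the measure and semigroup of this system. Its field is flat, so $\|\tilde P_su-\tilde\mu(u)\|_{L^1(\tilde\mu)}\leq\zeta$.

Let $F=P_s^{\Lambda_{2\rho}(x),+,\bc}u$. By \eqref{eq-mono}, $F-P_s^\bc u$ is nonnegative. By \eqref{eq-mono}, stationarity and Lemma~\ref{lem-mixing}(c), its mean under $\mu_\bc$ is at most
\[\mu^+_{\Lambda_{2\rho}(x),\bc}(u)-\mu_\bc(u)\leq\zeta\,.\]
In the same way $\|F-\tilde P_su\|_{L^1(\tilde\mu)}\leq\zeta$, so $F$ is within $2\zeta$ of a constant in $L^1(\tilde\mu)$. The function $F$ depends only on $\Lambda_{2\rho}(x)$, where the marginals of $\tilde\mu$ and $\mu_\bc$ differ by at most $\zeta$. This proves \eqref{eq-localL1}.

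Next let $W=k^{-1}\sum_x(\bb-\ba)_x\sigma_x$. Partition $U$ into at most $Ck^2$ cells $B$ using a grid of mesh $\ell$, and write $W=\sum_BW_B$ accordingly. Since $h\ell^{15/8}\leq C$, the bound \eqref{eq-var} shows that $\overline W_B=W_B-\E W_B$ has $L^4$ norm at most $C/k$ in every field.

Tilting $\mu_\bc$ by $e^{\theta W}$ with $|\theta|\leq2$ leaves the field at least $h/2$. Under such a tilt, Lemma~\ref{lem-mixing}(c) bounds the strong mixing coefficient $\alpha$ of two cells at distance $d$ by $Ce^{-c\min(d,\rho)/\ell}$. Davydov's inequality $|\cov(X,Y)|\leq8\alpha^{1/2}\|X\|_4\|Y\|_4$ (see~\cite{Davydov}) then gives
\[\var W\leq Ck^{-2}\big(k^2+k^4\zeta^{1/2}\big)\leq C\,.\]

Under $\mu_\bc$, write $\overline W_B=\int\big(\mathbf 1\{\overline W_B>y\}-\mu_\bc(\overline W_B>y)\big)dy$. By \eqref{eq-localL1} and Chebyshev's inequality,
\[\|P_s^\bc\overline W_B\|_{L^1(\mu_\bc)}\leq C\int\min\{\zeta,(ky)^{-2}\}\,dy\leq C\zeta^{1/2}/k\,.\]
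By reversibility, $\cov_{\mu_\bc}(P_s^\bc g,W)\leq Ck\zeta^{1/2}$ for all $g\in\cI(D)$. Lemma~\ref{lem-tilt} now yields, for $p$ large,
\begin{equation}\label{eq-onestep}
\big|\mu_{\bc\pm(\bb-\ba)/k}(P_s^\bc g)-\mu_\bc(g)\big|\leq Ck^{1/2}\zeta^{1/4}\leq k^{-2}\,.
\end{equation}
Finally let $\bc_i=\ba+i(\bb-\ba)/k$. By monotonicity,
\[P_t^\ba g\leq P_s^{\bc_{k-1}}\cdots P_s^{\bc_0}g\,,\qquad P_t^\bb g\geq P_s^{\bc_1}\cdots P_s^{\bc_k}g\,.\]
Each assertion follows from $k$ applications of \eqref{eq-onestep}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-anneal}}
We pass from the initial field to the final one in stages, through the constant fields $\pm2^jh_K$ that lie between them. In Part~1, one further stage leads to $\bh$ from $\max\bh$ (when descending) or from $\min\bh$ (when ascending).

For a stage whose smallest field magnitude is $h$, apply Lemma~\ref{lem-stage} with $k=\lceil16n/\ell_h\rceil$. If $2^jh_K\leq h<2^{j+1}h_K$, then $k\geq cK2^{8j/15}$, and each $j$ occurs a bounded number of times. Moreover $\rho\leq Cn(\log k)/k$. For $K_0$ large, the sum of $10\rho$ over all stages is therefore at most $n$. The errors sum to at most $C/K$. By admissibility, the required times sum to at most
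\[C\Theta\sum k\log k\,\Big(\frac{\log k}k\Big)^{7/4}\leq C\Theta K^{-1/2}\,.\]
Any additional time can be assigned to the last stage.

When starting from all-plus, we first run the dynamics in the field $h_0$ for time $C\log n$. This brings it within distance $1/n$ of its equilibrium. The extra time is affordable, since $\Theta K^{-1/2}\geq cn^{5/4}$.

In the descending schedule all fields are at least $\bh$, and in the ascending one all are at most $\bh$. Part~1 follows by monotonicity.

For Part~2, let $b=b_0>\dots>b_J=a$ be the successive fields. Let $B_0=\Lambda_{2m}$, and obtain $B_j$ from $B_{j-1}$ by reducing its radius by $4\rho$, with $\rho$ as in stage $j$. Then $B_J\supset\Lambda_m$. Let $\ba_j$ equal $b_j$ on $B_j$ and $b_{j-1}$ elsewhere. Define $g_J=g$ and $g_{j-1}=P_{s_j}^{B_{j-1},+,\ba_j}g_j$, where $s_j$ is the duration of stage $j$. By \eqref{eq-mono}, $P_t^{\Lambda_{2m},+,a}g\leq g_0$. Lemma~\ref{lem-stage} with $D=B_{j-1}$ and $U=B_j$ gives
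\[\mu^+_{B_{j-1},b_{j-1}}(g_{j-1})\leq\mu^+_{B_{j-1},\ba_j}(g_j)+1/k\leq\mu^+_{B_j,b_j}(g_j)+1/k\,.\]
Summing over the stages and using $\mu^+_{B_J,a}(g)\leq\mu^+_{\Lambda_m,a}(g)$ completes the proof.\qed

\section{Localizing the slowest mode}
Given $n\geq40$, let $r=2\lfloor n/40\rfloor$. For $G\in\cI(\Lambda_r)$, define its response to the boundary by
\[\Delta(G)=\mu^+_{\Lambda_{2r}}(G)-\mu^-_{\Lambda_{2r}}(G)\,.\]

\begin{theorem}\label{thm-local}
For every $A\geq1$ there is $\delta\in(0,1/40)$ with the following property. If $n\geq1/\delta$ and $(n,A\tau^*(n))$ is admissible, then some $G\in\cI(\Lambda_r)$ satisfies
\[\cE_{\mu_n}(G)\leq\frac1{\delta\,\tau^*(n)}\,,\qquad\Delta(G)\geq\delta\,.\]
\end{theorem}

\subsection{Response to boundaries and to fields}
We begin with two static lemmas relating $\Delta(G)$ to covariances with spins.

\begin{lemma}\label{lem-far}
Let $\mu=\mu_\infty$, or $\mu=\mu_N$ with $N\geq10r$. For $G\in\cI(\Lambda_r)$ and $x\notin\Lambda_{2r}$,
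\[\cov_\mu(G,\sigma_x)\geq c\,\Delta(G)\,r^{1/8}|x|^{-1/4}\,.\]
\end{lemma}
\begin{proof}
We use the Edwards--Sokal coupling with edge configuration $\omega$. Given $\omega$, the cluster signs are independent and uniform, so $\E[G\sigma_x\mid\omega]\geq0$.

Let $E$ be the event that some open circuit in $\Lambda_{2r}\setminus\Lambda_r$ surrounds $\Lambda_r$ and is connected to $x$. On $E$, the outermost open circuit $\gamma$ of this annulus is joined to $x$ outside $\gamma$. Condition on $\gamma$ and on the edges on and outside it. Then $\sigma_x$ is uniform, and given $\sigma_x$, the spins inside $\gamma$ form an Ising model with constant boundary condition $\sigma_x$. By monotonicity in the domain,
\[\cov_\mu(G,\sigma_x)=\E[G\sigma_x]\geq\tfrac12\Delta(G)\,\P(E)\,.\]
By FKG and (S1), $\P(E)\geq c\,\P(\Lambda_r\leftrightarrow x)$. By the one-arm bound, $\mu(\sigma_0\sigma_x)=\P(0\leftrightarrow x)\leq Cr^{-1/8}\P(\Lambda_r\leftrightarrow x)$. The lemma follows from the two-point estimate in (S1).
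\end{proof}

The second lemma says that an increasing observable cannot respond to a field without also responding to a distant boundary.

\begin{lemma}\label{lem-near}
Every $G\in\cI(\Lambda_r)$ satisfies $\cov_{\mu_n}(G,M)\leq Cn^{15/8}\Delta(G)^{1/3}$.
\end{lemma}
\begin{proof}
Let $\chi=\sum_x\mu_n(\sigma_0\sigma_x)\asymp n^{7/4}$ and $v=\var M=n^2\chi$. Write $\cov(G,M)=\alpha\sqrt v$, so that $0\leq\alpha\leq1$. Let $S=\T_n\setminus\Lambda_{2r}$. The conditional mean of $G$ given $\sigma_S$ ranges over an interval of length at most $\Delta(G)$. Hence
\begin{equation}\label{eq-covS}
\cov(G,M_S)\leq\Delta(G)\sqrt v\,.
\end{equation}
We now bound this covariance from below.

Sample $\sigma\sim\mu_n$ and observe $y_s=s\sigma+B_s$, where $B$ is an independent standard Brownian motion in $\mathbb R^{\T_n}$. Given the observation up to time $s$, the law of $\sigma$ is $\mu_{n,y_s}$. Denote its covariance by $\cov_s$. The filtering equation reads $d\mu_{n,y_s}(f)=\sum_x\cov_s(f,\sigma_x)\,d\tilde B_s(x)$ for a standard Brownian motion $\tilde B$. Therefore
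\begin{equation}\label{eq-SL}
\cov(f,g)=\E\cov_s(f,g)+\int_0^s\E\sum_x\cov_u(f,\sigma_x)\cov_u(g,\sigma_x)\,du\,.
\end{equation}

Put $a_s(x)=\cov_s(G,\sigma_x)\geq0$ and $b_s(x)=\cov_s(M_S,\sigma_x)$. By (S2), $0\leq b_s\leq b_0\leq\chi$. By (S1), $b_0\geq\theta\chi$ for an absolute constant $\theta\in(0,1]$. Also by (S2), the matrix $\cov_s(\sigma_x,\sigma_{x'})$ has nonnegative entries and row sums at most $\chi$. Its norm is thus at most $\chi$, which implies $\sum_xa_s(x)^2\leq\chi$.

Apply \eqref{eq-SL} to the pairs $(G,M)$ and $(\sigma_x,M_S)$. All terms are nonnegative, and we obtain
\[\E\sum_xa_s(x)\geq(1-s\chi)\,\alpha\sqrt v\,,\qquad\E[b_0(x)-b_s(x)]\leq s\chi^2\,.\]
In particular $\E\sum_x(b_0-b_s)^2\leq n^2s\chi^3$. By Cauchy--Schwarz,
\begin{align*}
\E\sum_xa_sb_s&\geq\theta\chi\,\E\sum_xa_s-\chi^{1/2}(n^2s\chi^3)^{1/2}\\
&\geq\chi\sqrt v\,\big(\theta\alpha(1-s\chi)-\sqrt{s\chi}\,\big)\,.
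\end{align*}
For $s\chi\leq(\theta\alpha/4)^2$ the last expression is at least $\frac12\theta\alpha\chi\sqrt v$. Integrating over these $s$ in \eqref{eq-SL}, for the pair $(G,M_S)$, gives $\cov(G,M_S)\geq(\theta\alpha)^3\sqrt v/32$. Together with \eqref{eq-covS}, this proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-local}}
Suppose that the theorem fails for some $A$, and write $\Theta=A\tau^*(n)$ and $\mu=\mu_n$. Call a sequence of functions $F=F_n$ \emph{slow} for $\pi=\pi_n$ if $\cE_\pi(F)=O(1/\Theta)$. Then there is a sequence $n\to\infty$ of admissible pairs $(n,\Theta)$ along which
\begin{equation}\label{eq-contra}
\Delta(G)\to0\quad\text{whenever $G\in\cI(\Lambda_r)$ is slow for $\mu$.}
\end{equation}
All asymptotics below are along this sequence, with the parameters $K$ and $J$ held fixed. These are sent to infinity afterwards.

Call $F\in\cI$ \emph{local} if it depends only on a translate of $\Lambda_r$, and \emph{trivial} if $\var_\mu F\to0$. For fixed $K$, the measures $\mu_{n,\bh}$ with $|\bh|\leq2h_K$ are comparable to $\mu$. So triviality may be tested under any of them, and a trivial $F$ has mean $\mu(F)+o(1)$ under each.

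\medskip\noindent\emph{Step 1: a local $G\in\cI$ that is slow for $\mu$ is trivial.}
By translation invariance, \eqref{eq-contra} and Lemma~\ref{lem-near}, we have $\cov_\mu(G,h_KM)\to0$. Lemma~\ref{lem-tilt} and \eqref{eq-var} give $\mu_{n,h_K}(G)-\mu_{n,-h_K}(G)\to0$. By \eqref{eq-sandwich}, the oscillation of $P_{t_K}G$ is at most $2\epsilon_K+o(1)$. By \eqref{eq-spectral}, $\|G-P_{t_K}G\|_2^2=O(K^{-1/2})$, with a constant independent of $K$. Now let $K\to\infty$.

\medskip\noindent\emph{Step 2: let $\pi=\mu_{n,\bh}$ with $-h_K\leq\bh\leq0$. Then a local $G\in\cI$ that is slow for $\pi$ is trivial.}
Let $B$ be the box on which $G$ depends, and let $G'=R^{\pi_B}_{J/\Theta}G$. The ratio $\mu_B/\pi_B$ is increasing. By Lemma~\ref{lem-resolvent} and \eqref{eq-marginal}, $G'$ is slow for $\mu$, so it is trivial by Step~1. By \eqref{eq-spectral} and \eqref{eq-marginal}, $\|G-G'\|^2_{L^2(\pi)}=O(1/J)$. Now let $J\to\infty$.

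\medskip\noindent\emph{Step 3: a Harnack inequality.} We claim that there is an absolute constant $c_0>0$ such that, for every fixed $K$ and every $F\in\cI(\T_n)$ that is slow for $\mu$,
\begin{equation}\label{eq-harnack}
\mu_{n,-h_K}(F)\geq c_0\,\mu(F)-o(1)\,.
\end{equation}
It is essential that $c_0$ does not depend on $K$.

Partition $\T_n$ into sets $B_1,\dots,B_q$, each contained in a translate of $\Lambda_{r/2}$, with $q$ bounded by an absolute constant. Let $\pi_i$ be the measure with field $-h_K$ on $B_1\cup\dots\cup B_i$ and zero field elsewhere. It suffices to prove that $\pi_{i+1}(F)\geq c\,\pi_i(F)-o(1)$ with $c$ absolute.

Write $\pi=\pi_i$, and let $\bh$ be its field. The density $u=\pi_{i+1}/\pi$ is a decreasing function of $\sigma_{B_{i+1}}$ and is bounded in $L^2(\pi)$. Choose $b=b(K)$ such that $\pi(u\wedge b)\geq\frac12$, and put $w=(u\wedge b)/b$.

Let $B$ be the translate of $\Lambda_r$ concentric with the chosen box containing $B_{i+1}$. Let $\nu=\mu^+_{B,\bh}$, $\lambda=J^2/\Theta$ and $G=R^\nu_\lambda w$. Since $w$ is decreasing, \eqref{eq-mono} gives $R_\lambda^\pi w\geq G$. The spin-flipped form of Lemma~\ref{lem-mixing}(a) gives
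\[\pi(G)\geq\nu(G)=\nu(w)\geq c\,\mu^-_{B,\bh}(w)\geq c\,\pi(w)\,.\]
The function $1-G$ is local and lies in $\cI$. It is slow for $\pi$ by Lemma~\ref{lem-resolvent} and \eqref{eq-marginal}, so it is trivial by Step~2.

Now put $F'=R^\mu_{J/\Theta}F$. Lemma~\ref{lem-resolvent} gives $\cE_\pi(F')\leq J/\Theta$, so $\|F'-R^\pi_\lambda F'\|_{L^2(\pi)}\leq J^{-1/2}$. Since $R_\lambda^\pi$ is self-adjoint and $F'\geq0$,
\begin{align*}
\pi(F'w)&\geq\pi(F'R_\lambda^\pi w)-J^{-1/2}\geq\pi(F'G)-J^{-1/2}\\
&\geq c\,\pi(F')\,\pi(w)-J^{-1/2}-o(1)\,.
\end{align*}
By \eqref{eq-spectral} and comparability, $\|F-F'\|_{L^1(\pi)}=O_K(J^{-1/2})$. Letting $J\to\infty$ gives $\pi(Fw)\geq c\,\pi(F)\pi(w)-o(1)$. Multiplying by $b$, we conclude that
\[\pi_{i+1}(F)\geq b\,\pi(Fw)\geq\tfrac c2\,\pi(F)-o(1)\,,\]
which proves \eqref{eq-harnack}.

\medskip\noindent\emph{Step 4: every $F\in\cI(\T_n)$ that is slow for $\mu$ is trivial.}
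Suppose first that $\mu(F=0)\geq\frac12$. By \eqref{eq-sandwich} and \eqref{eq-harnack}, we have $P_{t_K}F\geq c_0\mu(F)-\epsilon_K-o(1)$ at every configuration. On the other hand, $\|F-P_{t_K}F\|_2=O(K^{-1/4})$. Comparing the two bounds on $\{F=0\}$ and letting $K\to\infty$ shows that $\mu(F)\to0$.

For general $F$ with median $m$, apply this to $(F(\sigma)-m)_+$ and to $(m-F(-\sigma))_+$. Both are slow and lie in $\cI$.

\medskip\noindent\emph{Step 5: the contradiction.}
Choose a flat field $\bh$ whose gap $\lambda$ satisfies $\lambda\leq2/\tau^*(n)=2A/\Theta$. By symmetry, we may assume that its values lie in $[h,2h]$ with $h\geq0$. Since $\Theta\to\infty$, we have $h<h_0/2$ for large $n$.

Normalize an increasing eigenfunction for the gap, and add a constant, to obtain $f\in\cI$ with
\[f(-)=0\,,\qquad f(+)=1\,,\qquad|\cL_{\mu_{n,\bh}}f|\leq\lambda\,.\]
By Lemma~\ref{lem-resolvent}, $f$ is slow for $\mu$. By Step~4 it is trivial. Moreover, $|P^\bh_{t_K}f-f|\leq\lambda t_K$ at every configuration. Put $\gamma_K=2AC_0K^{-1/2}+\epsilon_K$, so that $\lambda t_K+\epsilon_K\leq\gamma_K$.

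Since $\bh\geq0$, the bound \eqref{eq-sandwich} gives $P_{t_K}^\bh f(-)\geq\mu_{n,-h_K}(f)-\epsilon_K$. Therefore
\[\mu(f)\leq\gamma_K+o(1)\,.\]
For the opposite bound we use Part~1 of Theorem~\ref{thm-anneal}. If $h\leq h_K$, comparison with the constant field $2h_K$ gives $\mu_{n,2h_K}(f)\geq1-\gamma_K$. If $h>h_K$, its two inequalities give $\mu_{n,\bh}(f)\geq1-\gamma_K$ and then $\mu_{n,h_K}(f)\geq1-2\gamma_K$. In either case,
\[\mu(f)\geq1-2\gamma_K-o(1)\,.\]
The last two displays are incompatible when $K$ is large.\qed

\section{Dynamic scaling}

\subsection{Growth of the relaxation time: proof of Theorem~\ref{thm-growth}}
We first show that
\begin{equation}\label{eq-growth}
\tau^*(m)\leq C\,(m/N)^{7/4}\,\tau(N)\qquad\text{for all }N\geq3\text{ and }3\leq m\leq2N\,.
\end{equation}
Let $n$ maximize $\tau^*(m)/m^{7/4}$ over this range. It suffices to treat $m=n$. By the choice of $n$, the pair $(n,\tau^*(n))$ is admissible. Take $\delta$ from Theorem~\ref{thm-local} with $A=1$.

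If $n<1/\delta$, the claim follows from the bound $\tau(N)\geq\var(M)/\cE(M)\geq cN^{7/4}$.

Otherwise, let $G$ be given by Theorem~\ref{thm-local}. Since $10r\leq N$, we may regard $G$ as a function on $\T_N$. By Lemma~\ref{lem-mixing}(b), $\cE_{\mu_N}(G)\leq C/\tau^*(n)$. Let $U$ be the sum of $q\asymp(N/n)^2$ translates of $G$ with disjoint supports. Then
\[\cE_{\mu_N}(U)=q\,\cE_{\mu_N}(G)\leq Cq/\tau^*(n)\,.\]
By FKG and Lemma~\ref{lem-far}, $\cov(U,M)\geq cqn^{1/8}N^{7/4}$. Hence
\[\var U\geq\frac{\cov(U,M)^2}{\var M}\geq cq^2(n/N)^{1/4}\,.\]
It follows that $\tau(N)\geq\var(U)/\cE_{\mu_N}(U)\geq c(N/n)^{7/4}\tau^*(n)$, which proves \eqref{eq-growth}.

Taking $m\leq N$ in \eqref{eq-growth} gives the lower bound on the ratio in Theorem~\ref{thm-growth}. Taking $m=N$ gives $\tau^*\asymp\tau$, which contains the claim about fields. Taking $N\leq m\leq2N$ and iterating gives the upper bound on the ratio.

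We also see that $(n,C\tau(n))$ is admissible for \emph{every} $n$. So Theorem~\ref{thm-anneal} always applies with $\Theta=C\tau(n)$, and Theorem~\ref{thm-local} applies for all large $n$ with an absolute $A$. Combined with Lemmas~\ref{lem-mixing}(b) and~\ref{lem-far}, the latter provides $G_n\in\cI(\Lambda_r)$ such that
\begin{equation}\label{eq-Gn}
\cE_{\mu_\infty}(G_n)\leq\frac C{\tau(n)}\,,\quad\cov_{\mu_\infty}(G_n,M_{\Lambda_n})\geq cn^{15/8}\,,\quad\var_{\mu_\infty}G_n\geq c\,.
\end{equation}
The third bound follows from the second and \eqref{eq-var}. By Lemma~\ref{lem-mixing}(b), the first and third also hold under every $\mu^\xi_{\Lambda_n}$. This proves the last claim of the theorem.\qed

\subsection{Absence of cutoff: proof of Theorem~\ref{thm-nocutoff}}
Write $\tau=\tau(n)$ and
\[\Phi(t)=\sup_{g\in\cI}\big[P_tg(+)-P_tg(-)\big]\,.\]
Since $P_t(+,\cdot)$ has an increasing density, $d_n^+\leq\Phi$. By spin-flip symmetry, $\Phi\leq2d_n^+$. The increasing eigenfunction shows that $\Phi(t)\geq e^{-t/\tau}$, which gives the lower bound. Both upper bounds in the theorem will follow from $\Phi(t)\leq Ce^{-t/\tau}$.

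Fix an absolute $K\geq K_0$ such that $t_K\leq\tau$ and $2e\epsilon_K\leq\frac12$. We may assume that $n\geq K$, since the desired bound is standard for each of the finitely many smaller tori. For $g\in\cI$, the function $P_sg$ is increasing, has oscillation at most $\Phi(s)$, and has standard deviation at most $e^{-s/\tau}$. Apply \eqref{eq-sandwich} to an affine rescaling of $P_sg$, and use the comparability of $\mu_{n,\pm h_K}$ with $\mu_n$. This gives
\[\Phi(s+t_K)\leq Ce^{-s/\tau}+2\epsilon_K\Phi(s)\,.\]
Thus $\phi(s)=e^{s/\tau}\Phi(s)$ satisfies $\phi(s+t_K)\leq Ce+\frac12\phi(s)$. Since $\phi\leq e$ on $[0,t_K]$, it is bounded by an absolute constant.

Finally, given $s>0$, choose $K=K(s)$ such that $t_K\leq s\tau$ and $\epsilon_K\leq\frac14$. Let $E$ be an increasing event that attains $d_n^+(s\tau)$. By \eqref{eq-sandwich} and comparability, for $n\geq K$,
\[d_n^+(s\tau)\leq\min\big\{1-\mu_n(E)\,,\ C_K\,\mu_n(E)^{1/2}+\tfrac14\big\}\,.\]
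The right-hand side is bounded away from $1$.\qed

\subsection{Decay in the plane: proof of \eqref{eq-main}}
Let $m(t)=\E_+X_t(0)$. By monotonicity and symmetry, $|P_t\sigma_0|\leq m(t)$. The autocorrelation at time $2t$ equals $\|P_t\sigma_0\|_2^2$, with the norm taken under $\mu_\infty$. In view of Theorem~\ref{thm-growth}, it therefore suffices to prove that for all large $n$,
\begin{align}
m(t)&\leq Cn^{-1/8}&&\text{if }t\geq C\tau(n)\,,\label{eq-up}\\
\|P_t\sigma_0\|_2&\geq cn^{-1/8}&&\text{if }t\leq c\tau(n)\,.\label{eq-low}
\end{align}

For \eqref{eq-up}, let $B=\Lambda_{\lfloor n/2\rfloor}$, $K_0\leq K\leq n$ and $\ell=\lceil n/K\rceil$. By (S1) and (S2), for $x\in B$,
\[\mu^+_{\Lambda_n,h_K}(\sigma_x)\leq\mu^+_{\Lambda_\ell,h_K}(\sigma_0)\leq C\ell^{-1/8}+Ch_K\ell^{7/4}\leq C(K/n)^{1/8}\,.\]
Apply Part~2 of Theorem~\ref{thm-anneal} with $a=h_K$, followed by \eqref{eq-var} and Chebyshev's inequality. For a suitable absolute $C'\geq4$ and all $t\geq C\tau(n)$, we get
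\[\P_+\big(M_B(X_t)>C'K^{1/8}n^{15/8}\big)\leq CK^{-1/4}\,.\]
This holds for every $K\in[K_0,n]$, and at $K=n$ the threshold exceeds $|B|$. So $\P_+(M_B(X_t)>yn^{15/8})\leq Cy^{-2}$ for all $y>0$. Integrating gives $|B|\,m(t)\leq Cn^{15/8}$.

For \eqref{eq-low}, combine \eqref{eq-Gn}, \eqref{eq-spectral} and \eqref{eq-var}. If $t\leq c\tau(n)$ with $c$ small, they give
\[c'n^{15/8}\leq\cov(P_tG_n,M_{\Lambda_n})=\cov(G_n,P_tM_{\Lambda_n})\leq|\Lambda_n|\,\|P_t\sigma_0\|_2\,,\]
as required.\qed

\subsection{The gap in a small field: proof of \eqref{eq-main-field}}
Write $\ell=\ell_h$. For the lower bound, take $G_\ell\in\cI(\Lambda_r)$ from \eqref{eq-Gn}, and let $\pi$ and $\pi'$ be the marginals of $\mu_\infty$ and $\mu_{\infty,h}$ on $\Lambda_r$. The ratio $\pi'/\pi$ is increasing. The two measures are comparable, as one sees by conditioning on the spins outside $\Lambda_{2r}$ and using \eqref{eq-var} and Lemma~\ref{lem-mixing}(b).

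Let $G'=R^\pi_{J/\tau(\ell)}G_\ell$, with $J$ a large absolute constant. By \eqref{eq-spectral} and \eqref{eq-marginal}, $\var_\pi G'\geq c$, and hence $\var_{\pi'}G'\geq c'$. By Lemma~\ref{lem-resolvent} and \eqref{eq-marginal}, $\cE_{\mu_{\infty,h}}(G')\leq J/\tau(\ell)$. Thus $\lambda_\infty(h)\leq C/\tau(\ell)$.

The upper bound requires a local form of Theorem~\ref{thm-nocutoff}.

\begin{lemma}\label{lem-box}
For every $\epsilon\in(0,1)$ there is $C_\epsilon$ such that for all $n\geq C_\epsilon$, $|h|\leq h_0$, $g\in\cI(\Lambda_n)$ and $t\geq C_\epsilon\tau(n)$,
\[P_t^{\Lambda_{8n},+,h}g\leq\mu^+_{\Lambda_n,h}(g)+\epsilon\,,\qquad P_t^{\Lambda_{8n},-,h}g\geq\mu^-_{\Lambda_n,h}(g)-\epsilon\,.\]
\end{lemma}
\begin{proof}
By symmetry it suffices to prove the first bound, at the all-plus state. Fix $K\geq K_0$ with $\epsilon_K\leq\epsilon/4$. If $h\geq h_K$, the bound follows from Part~2 of Theorem~\ref{thm-anneal}. Otherwise let $h'=\max(h,-h_K)$, and define
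\[g'=P_{t_K}^{\Lambda_{2n},+,h}g\,,\qquad\nu=\mu^+_{\Lambda_{2n},h'}\,,\qquad G=R^\nu_\lambda g'\,.\]
Then $\nu(G)=\nu(g')\leq\mu^+_{\Lambda_n,h}(g)+\epsilon/4$. This holds by Theorem~\ref{thm-anneal} if $h<h'$, and by stationarity if $h=h'$.

Under the torus measure $\mu_{10n,h'}$, the function $G$ has mean at most $\nu(G)$. Its Dirichlet form is at most $\lambda$ by Lemma~\ref{lem-resolvent}, so its variance is at most $C\lambda\tau(n)$ by Theorem~\ref{thm-growth}. The marginals of $\mu_{10n,h'}$ and $\mu^+_{\Lambda_{4n},h_K}$ on $\Lambda_{2n}$ are comparable. Taking $\lambda=c_\epsilon/\tau(n)$ therefore gives $\mu^+_{\Lambda_{4n},h_K}(G)\leq\nu(G)+\epsilon/4$. Another application of Theorem~\ref{thm-anneal} yields
\[P_{t_K}^{\Lambda_{8n},+,h_K}G(+)\leq\mu^+_{\Lambda_n,h}(g)+3\epsilon/4\,.\]
By \eqref{eq-mono}, the left-hand side is at least $\E\big[P_{2t_K+S}^{\Lambda_{8n},+,h}g(+)\big]$, where $S$ is exponential with rate $\lambda$. Since $P_tg(+)$ is nonincreasing in $t$, the claim holds for all $t\geq2t_K+\lambda^{-1}\log(4/\epsilon)$.
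\end{proof}

Now let $P_t$ be the semigroup on $\Z^2$ in the field $h$, and put
\[\Psi(t,n)=\sup_{g\in\cI(\Lambda_n)}\|P_tg-\mu_{\infty,h}(g)\|_\infty\,.\]
Fix $\epsilon<1/8$. Let $n\geq n_0=\ell\lceil\log\ell\rceil^2$. At such scales the error in Lemma~\ref{lem-mixing}(c) is at most $\zeta=Ce^{-c\log^2\ell}$, and $\zeta\leq\epsilon$ for small $h$.

Given $g\in\cI(\Lambda_n)$, let $s_n=C_\epsilon\tau(2n)$ and $F^\pm=P_{s_n}^{\Lambda_{16n},\pm,h}g$. Then $F^-\leq P_{s_n}g\leq F^+$. By Lemma~\ref{lem-box} at scale $2n$, both $F^+$ and $F^-$ have oscillation at most $4\epsilon$. By \eqref{eq-mono} and stationarity, their means under $\mu_{\infty,h}$ are within $\zeta$ of $\mu_{\infty,h}(g)$. Hence
\[\Psi(t+s_n,n)\leq4\epsilon\,\Psi(t,16n)+\zeta\,.\]

Let $p$ be a large absolute constant. Iterate this inequality $k=\lceil p\log\ell/\log(1/4\epsilon)\rceil$ times, starting from $n_0$. By Theorem~\ref{thm-growth}, the total time is at most $C'_\epsilon(16^k\log^2\ell)^C\tau(\ell)$. Given $\eta\in(0,1)$, choose $\epsilon$ so small that this is at most $T=\ell^{\eta/2}\tau(\ell)$ for all large $\ell$. Then $\psi(t)=P_t\sigma_0(+)-P_t\sigma_0(-)$ satisfies $\psi(T)\leq C\ell^{-p}$. Since $T\leq\ell^C$, we may choose $p$ so that $T^2\psi(T)\to0$ as $h\downarrow0$.

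We finish with the bootstrap of Holley~\cite{Holley} and Martinelli and Olivieri~\cite{MO}. At time $t\geq1$, the coupled chains started from $\pm$ agree on $\Lambda_{\lceil Ct\rceil}$ except with probability $Ct^2\psi(t)$. If they agree there, finite speed of propagation shows that they disagree at the origin at time $2t$ with probability at most $Ce^{-t}$. In any case, their conditional expected difference at the origin at time $2t$ is at most $\psi(t)$. Therefore
\[\psi(2t)\leq Ct^2\psi(t)^2+Ce^{-t}\,.\]
For a suitable absolute $C'$, the function $x(t)=C't^2(\psi(t)+e^{-t/2})$ consequently satisfies $x(2t)\leq x(t)^2$. For small $h$ we have $x(T)\leq1/e$, and so $\psi(2^jT)\leq e^{-2^j}$ for all $j\geq0$.

For every function $f$ of finitely many spins, the oscillation of $P_tf$ is at most $C_f\psi(t)$. Such functions are dense in $L^2(\mu_{\infty,h})$, so the spectral theorem gives $\lambda_\infty(h)\geq1/T$. This completes the proof of Theorem~\ref{thm-scaling}.\qed

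\end{document}
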